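\documentclass{amsart}
\usepackage{amssymb,amsmath,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Qb}{\breve{\mathbb{Q}}_p}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Spa}{Spa}

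\begin{document}
\title[Fundamental groups of $p$-adic period domains]{On fundamental groups of $p$-adic period domains with arbitrary Newton point}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(G,b,\mu)$ be a local Shimura datum, with $b$ not necessarily basic, and let $\F^a$ be its period domain over a complete algebraically closed field. By an explicit rule on the Dynkin diagram we attach to it a local Shimura datum for an anisotropic group, and we prove that the two period domains have the same finite \'etale coverings. In particular $\F^a$ is simply connected whenever $G$ is quasi-split. For non-basic $b$ it can fail to be so even if $G$ is simple and isotropic and the datum is Hodge--Newton irreducible. We also prove, for arbitrary $b$ and $\mu$, that the weakly admissible locus is simply connected if and only if its invertible functions are constant.
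\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p$, a connected reductive group $G$ over $\Qp$, an element $b\in G(\Qb)$ and a conjugacy class $\mu$ of cocharacters of $G$. The filtrations of type $\mu$ on the isocrystal defined by $b$ form a flag variety $\F$. Rapoport and Zink \cite{RZ96} showed that the weakly admissible ones form an analytic open subset $\F^{wa}$. Suppose that $(G,b,\mu)$ is a local Shimura datum, that is, $\mu$ is minuscule and $b\in B(G,\mu)$. Then there is a smaller open subset $\F^a$, with the same classical points, over which the corresponding crystalline representations form a local system (\cite{Ha13}, \cite{KL15}, \cite{SW20}). It is the image of the period morphism of the local Shimura variety. The two oldest examples behave in opposite ways. Drinfeld's space has an infinite tower of connected finite \'etale coverings \cite{Dr76}. The period domain of Gross and Hopkins is a projective space, and the Lubin--Tate tower over it is seen only by the larger fundamental group of de Jong \cite{dJ95}.

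Period domains are geometrically connected by a theorem of Gleason and Louren\c{c}o \cite{GL22}, which answers a question of Hartl. For basic $b$ and quasi-split $G$, the compactly supported cohomology of $\F^{wa}$ is known from work of Orlik and of Colmez, Dospinescu, Hauseux and Nizio\l{} (see \cite{DOR10}, \cite{CDHN21}). Rapoport asked for the fundamental group of the analogous domains over finite fields, and Orlik \cite{Or07} proved that it is trivial unless a Drinfeld space is involved. This is the closest earlier result that we know.

In this article we treat the $p$-adic problem for every $b$. There are two difficulties. The complement of $\F^a$ is not a subvariety, so Zariski--Nagata purity is not available. More seriously, a non-basic $b$ has no analogue over finite fields. The family of bundles on the Fargues--Fontaine curve parametrized by $\F$ need not be versal in that case, and its Newton strata need not have the codimension that they have for basic $b$. Coverings then appear which cannot be predicted from the group or from a Hodge--Newton decomposition (Example \ref{ex:six}).

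We measure a non-admissible point by the size of a field of definition. To bound this size we deform a bundle into a semistable one and carry a parabolic reduction along. This locates the points of codimension one in the boundary. Away from them, generic affine lines stay inside the period domain and trivialize its coverings. Several ingredients come from elsewhere. Counting a modification from its two ends is the method of Caraiani and Scholze \cite[\S4.2]{CS17}. Starting from the Harder--Narasimhan parabolic of $b$ and enlarging its Levi subgroup by successive averaging is the method of \cite{GL22}, which works with cohomological dimension and needs only that the boundary has positive codimension. The use of lines imitates the familiar proof that rationally connected varieties are simply connected.

\subsection{Preliminaries and statement of results}

We write $\Gamma$ for the absolute Galois group of $\Qp$, and we fix a complete algebraically closed extension $C$ of $\Qb$. Period domains are regarded as Berkovich spaces over $C$, and $\pi_1$ is the profinite group which classifies finite \'etale coverings. A non-empty period domain depends only on the adjoint datum, so we assume that $G$ is adjoint. Groups over finite extensions of $\Qp$ are included by Weil restriction.

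\begin{notation}
Let $H$ be the quasi-split inner form of $G$, with a maximal torus $T$ in a Borel subgroup $B$, both defined over $\Qp$. Let $\Delta$ be the set of absolute simple roots and let $\omega_\alpha$ be the fundamental weights. An \emph{orbit} is a $\Gamma$-orbit $O\subset\Delta$, and we put $\omega_O=\sum_{\alpha\in O}\omega_\alpha$.

We write $G$ as the $\sigma$-centralizer $J_{b_0}$ of a basic element $b_0\in H(\Qb)$, and we choose $\xi\in X_*(T)$ lifting the Kottwitz invariant $\kappa(b_0)\in\pi_1(H)_\Gamma$. We define
\[
\epsilon_O\in(0,1]\qquad\text{by}\qquad \epsilon_O\equiv\pr{\xi}{\omega_O}\pmod{\Z}.
\]
This is independent of $\xi$. If $G$ is quasi-split, every $\epsilon_O$ equals $1$.

We take $\mu\in X_*(T)$ dominant, and we denote $\Gamma$-averages by $\diamond$. Let $\nu$ be the dominant Newton point of $b$, and let
\[
I=\{\alpha\in\Delta:\pr{\nu}{\alpha}=0\},\qquad \theta=\mu^\diamond-\nu,\qquad \theta_O=\pr{\theta}{\omega_O}\geq0 .
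\]
For a $\Gamma$-stable $J\subset\Delta$ we let $M_J$ be the standard Levi subgroup, $H_J$ its adjoint group and $2\rho_J$ the sum of its positive roots, with $\rho=\rho_\Delta$. We let $\partial J$ be the set of simple roots outside $J$ which are adjacent to $J$. Finally, $\av_J$ is the projection of $X_*(T)_{\mathbb Q}$ onto $J^\perp$ along the coroots of $J$.
\end{notation}

\begin{definition}\label{def:critical}
A \emph{chain of degree $n\geq2$} is a $\Gamma$-stable set $S\subset\Delta$ whose connected components have type $A_{n-1}$ and are permuted transitively by $\Gamma$, the stabilizer of a component acting trivially on it. It is \emph{critical} if
\begin{enumerate}
\item[(a)] $\partial S\cap I=\varnothing$;
\item[(b)] $\pr{\mu}{\alpha}\neq0$ for some $\alpha\in S$;
\item[(c)] $\pr{\av_S\theta}{\omega_O}+\epsilon_O=1/n$ for some orbit $O\subset S$.
\end{enumerate}
\end{definition}

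\begin{theorem}\label{thm:adm}
Let $(G,b,\mu)$ be a local Shimura datum and let $\Sigma$ be the union of its critical chains.
\begin{enumerate}
\item[(i)] There is a local Shimura datum for an anisotropic inner form $G_\Sigma$ of $H_\Sigma$, with period domain $\F^a_\Sigma$, and a surjective morphism $q:\F^a\to\F^a_\Sigma$.
\item[(ii)] The morphism $q$ induces an isomorphism $\pi_1(\F^a)\simeq\pi_1(\F^a_\Sigma)$.
\item[(iii)] $\F^a$ is simply connected if and only if there is no critical chain. Otherwise $\pi_1(\F^a)$ maps onto an infinite closed subgroup of $G_\Sigma(\Qp)$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:qs}
If $G$ is quasi-split, then $\F^a$ and $\F^{wa}$ are simply connected for every local Shimura datum $(G,b,\mu)$. In particular this holds for the period domain of every $p$-divisible group over $\bar{\mathbb F}_p$.
\end{corollary}

For basic $b$, a critical chain is just an anisotropic simple factor of $G$ on which $\mu$ is non-trivial, and $q$ is the projection of a product. The substance of Theorem \ref{thm:adm} lies in the non-basic case. The theorem does not describe the groups $\pi_1(\F^a_\Sigma)$ themselves, which include the fundamental groups of Drinfeld's spaces.

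Next we consider the weakly admissible locus, for which $\mu$ need not be minuscule. We identify rational weights and coweights by the Killing form $(\ ,\ )$. Let $\Lambda$ be the set of rational cocharacters of $J_b$ defined over $\Qp$. These are rational cocharacters of $G$ over $\Qb$ which commute with the Newton cocharacter $\nu_b$. Let $P(\lambda)$ be the parabolic subgroup given by the non-negative weights of $\lambda$. For $\alpha\in\Delta$ with orbit $O$, put
\[
\Lambda(\alpha)=\{\lambda\in\Lambda\text{ conjugate to }-\omega_O:\ (\nu_b,\lambda)+\pr{\mu}{\omega_O}<\pr{\mu}{\alpha}\}.
\]

\begin{theorem}\label{thm:wa}
Let $b$ and $\mu$ be arbitrary, with $\F^{wa}\neq\varnothing$. The following are equivalent.
\begin{enumerate}
\item[(i)] $\F^{wa}$ is simply connected.
\item[(ii)] Every invertible analytic function on $\F^{wa}$ is constant.
\item[(iii)] For each $\alpha\in\Delta$, the set $\{P(\lambda):\lambda\in\Lambda(\alpha)\}$ has at most one element.
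\end{enumerate}
\end{theorem}

\section{Overview of the theory}

\subsection{Valued fields}

For an extension $K/K_0$ of real valued fields, $d(K/K_0)$ is the sum of the transcendence degree of the residue extension and the rational rank of $|K^\times|/|K_0^\times|$. Elements $a_1,\dots,a_r\in K^\times$ are \emph{independent} over $K_0$ if every polynomial in them over $K_0$ has the norm of its largest monomial. This property is kept when the $a_i$ are replaced by $a_i'$ with $|a_i'-a_i|<|a_i|$.

The number $d(K/K_0)$ is the supremum of the lengths of independent families, and these may be chosen in any subring containing $K_0$ with dense fraction field. It is additive in towers. It is unchanged by completion, algebraic closure and tilting, and adjoining one element raises it by at most one. See \cite[\S9.1]{Be90} and \cite{Te04}.

From now on the letter $K$, with any decoration, denotes a complete algebraically closed extension of $C$. For a point $x$ of an analytic space over $K_0$ we write $K_0(x)$ for the completed algebraic closure of $\mathcal H(x)$, and $d(x)=d(K_0(x)/K_0)$. This is at most the dimension of any subvariety containing $x$.

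\subsection{Bundles on the Fargues--Fontaine curve}

A \emph{bundle over $K$} is a bundle on the curve $X_K$ of \cite{FF18} attached to $K^\flat$. This curve has a point $\infty$ with residue field $K$ and completed local ring $\BdR^+(K)$. We fix a uniformizer $t$ of $\BdR^+(C)$. An object is \emph{defined over} $K_0\subset K$ if it is pulled back from $X_{K_0}$. We write $\V^{>0}$ for the part of positive slope of a vector bundle $\V$.

\begin{theorem}[{\cite{Fa20}, \cite[Prop.~III.5.1]{FS21}}]\label{thm:class}
Let $L$ be a connected reductive group over $\Qp$.
\begin{enumerate}
\item[(i)] The map $c\mapsto\E_c$ is a bijection from $B(L)$ to the isomorphism classes of $L$-bundles over $K$, and $\E_c$ is semistable if and only if $c$ is basic. The vector bundle attached to a representation has slopes $-\pr{\nu_c}{\chi}$, where $\chi$ runs through the weights.
\item[(ii)] Every automorphism of $\E_c$ over $K$ is uniquely of the form $j\exp(u)$, with $j\in J_c(\Qp)$ and $u\in H^0(X_K,(\ad\E_c)^{>0})$.
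\end{enumerate}
\end{theorem}

Thus two $L$-bundles over $K_0$ which become isomorphic over $K$ are already isomorphic over $K_0$. If they are semistable, every isomorphism between them is defined over $K_0$. We put $\delta(\E)=\deg(\ad\E)^{>0}$.

\begin{theorem}[{\cite[Thm.~V.3.7]{FS21}}]\label{thm:chart}
Let $Q=MU$ be a parabolic subgroup of a quasi-split group $L$. Let $c\in B(M)$ be a basic class such that $\E_c\times^M\Lie U$ has only negative slopes. Let $\Bun_Q^c$ be the stack of $Q$-bundles whose Levi bundle is $\E_c$ at all geometric points. Then $\Bun_Q^c\to\Bun_L$ is partially proper, representable in locally spatial diamonds and cohomologically smooth.
\end{theorem}

In particular this morphism is universally open \cite[Prop.~23.11]{Sc17}. Its image therefore contains a semistable bundle, since the basic points are dense in $|\Bun_L|$ \cite{Vi21}.

Let $B^-$ be the Borel subgroup opposite to $B$, and let $P_J=M_JB^-$. Let $\cP$ be a $P_J$-bundle with Levi bundle $\E_c$, where $c\in B(M_J)$. We write $\nu(\cP)$ for the $M_J$-dominant Newton point of $c$, and
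\[
v(\cP)=\av_J\nu(\cP),\qquad \delta(\cP)=\delta(\E_c)=\pr{\nu(\cP)}{2\rho_J}.
\]
We say that $\lambda\in X_*(T)$ \emph{lifts} $\cP$ if it maps to $\kappa_{M_J}(c)$. In that case $v(\cP)=\av_J\lambda^\diamond$. The line bundle attached to a character $\chi$ of $P_J$ has degree $-\pr{v(\cP)}{\chi}$. Hence extending the structure group to $P_{J'}$ replaces $v(\cP)$ by $\av_{J'}v(\cP)$. If $\cP$ is a reduction of the $H$-bundle $\E$, then $\cP\times^{P_J}\Lie P_J$ is a subbundle of $\ad\E$ of degree $\pr{v(\cP)}{2\rho}$. Applying this after extension to $P_{\Delta\setminus O}$ gives
\begin{equation}\label{eq:ss}
\pr{v(\cP)}{\omega_O}\leq0\qquad\text{if $\E$ is semistable and $O\cap J=\varnothing$.}
\end{equation}
Let $J'=\{\alpha\in J:\pr{\nu(\cP)}{\alpha}=0\}$. The class $c$ comes from a basic class of $M_{J'}$ with Newton point $\nu(\cP)$. The Harder--Narasimhan reduction of $\E_c$ thus gives a reduction $\cP'$ of $\cP$ to $P_{J'}$, which we call the \emph{refinement} of $\cP$. It has $\delta(\cP')=0$ and $v(\cP')=\nu(\cP)$, and every lift of $\cP'$ is a lift of $\cP$.

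\subsection{Admissible loci}\label{sec:adm}

Until \S\ref{sec:wa}, $(G,b,\mu)$ is a local Shimura datum. Twisting by $b_0$ identifies $G$-bundles with $H$-bundles, compatibly with modifications and Newton points \cite[\S5]{CFS21}. We therefore regard $b$ as an element of $H(\Qb)$ whose Kottwitz invariant is the class of $\mu+\xi$. After $\sigma$-conjugation, $b$ is a basic element of $M_I(\Qb)$ with Newton point $\nu$. We fix $\lambda_0\in X_*(T)$ such that $\lambda_0+\mu$ maps to $\kappa_{M_I}(b)$. Then
\begin{equation}\label{eq:lambda}
\pr{\lambda_0}{\omega_O}\equiv\epsilon_O \bmod \Z\ \text{ for all }O,\qquad \pr{\lambda_0}{\omega_O}=-\theta_O\ \text{ if }O\cap I=\varnothing .
\end{equation}

We have $\F=H_C/P(\mu)$, with base point $x_0$. Since $\mu$ is minuscule, $\F(K)$ is identified with $H(\BdR^+)\mu(t)^{-1}H(\BdR^+)/H(\BdR^+)$. A point $x$ therefore defines a modification $\E_{b,x}$ of $\E_b$ at $\infty$, and $\F^a$ is the open subset where $\E_{b,x}$ is semistable \cite[\S\S2--3]{CFS21}.

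For $J\supset I$, the $P_J$-reduction of $\E_b$ defined by $b$ extends from $X_K\setminus\{\infty\}$ to a unique reduction $\cP_J^x$ of $\E_{b,x}$. Write $x=gwx_0$, with $g\in P_J(K)$ and $w$ in the Weyl group, and lift $g$ to $P_J(\BdR^+)$. Then $\cP_J^x$ is obtained by regluing with $g\cdot(w\mu)(t)^{-1}$, so it is lifted by $\lambda_0+\mu-w\mu$ \cite[Lemma~3.5.5]{CS17}. Any other lift has the same pairing with $\omega_O$ modulo $\Z$. Using a lift of the refinement, we obtain
\begin{equation}\label{eq:int}
\pr{\nu(\cP_J^x)}{\omega_O}\equiv\epsilon_O \bmod\Z\qquad\text{if $O\subset J$ and $\nu(\cP^x_J)$ is positive on $O$.}
\end{equation}

Suppose that $S$ is $\Gamma$-stable and that $I\cup S\subset J\subset\Delta\setminus\partial S$. Then $H_S$ is a quotient of $P_J$. Let $b_S$ and $\mu_S$ be the images of $b$ and $\mu$, and let $\F_S$ be the flag variety of $\mu_S$. The open orbit $P_Jx_0$ has a $P_J$-equivariant projection $q$ to $\F_S$. For $x$ in this orbit, the push-forward of $\cP_J^x$ to $H_S$ is $\E_{b_S,q(x)}$.

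\section{Fields of definition of parabolic reductions}

\begin{lemma}\label{lem:vect}
Let $\V$ be a vector bundle over $K_0$ and let $m=|\deg\V|$.
\begin{enumerate}
\item[(i)] If the slopes of $\V$ are $\geq0$, every section over $K\supset K_0$ is defined over some $K_1$ with $d(K_1/K_0)\leq m$.
\item[(ii)] If the slopes of $\V$ are $\geq0$, there is a section over some $K\supset K_0$ all of whose fields of definition $K_1\supset K_0$ satisfy $d(K_1/K_0)\geq m$.
\item[(iii)] If the slopes of $\V$ are $\leq0$, every class in $H^1(X_K,\V)$ comes from some $K_1$ with $d(K_1/K_0)\leq m$.
\end{enumerate}
\end{lemma}

\begin{proof}
A stable bundle is the direct image of a line bundle $\cO(k\infty')$ on an unramified covering of the curve, with $\infty'$ above $\infty$. If the slopes are $\geq0$, there is therefore a chain $\cO^r=\V_0\subset\dots\subset\V_m=\V$ whose successive quotients have length one and are supported at $\infty$. Since $H^1(\cO)=0$, all $H^1(\V_j)$ vanish, and for every $K$ we have exact sequences
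\[
0\to H^0(X_K,\V_{j-1})\to H^0(X_K,\V_j)\to K\to0 .
\]
We argue by induction on $j$, for all base fields at once, starting from $H^0(\cO)=\Qp$.

For (i), adjoin to $K_0$ the image of the section in $K$, lift this image over the resulting field, and apply the induction hypothesis to the difference. For (ii), let $K'$ be obtained from $K_0$ by adjoining one independent element $a$, and lift $a$ to a section $s_1$ of $\V_j$ over $K'$. Let $s_2$ be a section of $\V_{j-1}$ given by the induction hypothesis over $K'$. A field of definition of $s_1+s_2$ contains $a$, hence $K'$, and so it is a field of definition of $s_2$.

For (iii), use the dual chain $\V=\V_m\subset\dots\subset\V_0=\cO^r$ and the exact sequences $K\to H^1(X_K,\V_j)\to H^1(X_K,\V_{j-1})\to0$.
\end{proof}

\begin{proposition}\label{prop:red}
Let $L$, $Q=MU$ and $c$ be as in Theorem \ref{thm:chart}, and put $m=-\deg(\E_c\times^M\Lie U)$. Let $\E$ be an $L$-bundle over $K_0$. Then every $Q$-reduction $s$ of $\E$ over $K\supset K_0$ with Levi bundle $\E_c$ is defined over some $K_1$ with $d(K_1/K_0)\leq m$.
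\end{proposition}

\begin{proof}
\emph{The semistable case.} Let $\mathcal Q$ be the $Q$-bundle underlying $s$, and let $U=U_1\supset U_2\supset\cdots$ be the lower central series. The bundle $\mathcal Q/U_1$ descends to $K_0$. If $\mathcal Q/U_j$ descends to some field, it lifts to a $Q/U_{j+1}$-bundle over that field, because $H^2$ of a vector bundle vanishes. Over $K$, this lift differs from $\mathcal Q/U_{j+1}$ by a class in $H^1(X_K,\E_c\times^M U_j/U_{j+1})$. By Lemma \ref{lem:vect}(iii), $\mathcal Q$ therefore descends to some $K_1$ with $d(K_1/K_0)\leq m$. If $\E$ is semistable, the isomorphism $\mathcal Q\times^QL\simeq\E$ is then defined over $K_1$, and so is $s$.

\emph{Change of base field.} Let $Y$ be a locally spatial diamond over $K_0^\flat$ and let $y$ be a $K$-point of $Y$. By \cite[Prop.~11.24]{Sc17}, $y$ lifts to a $K$-point $\tilde y$ of an affinoid perfectoid space $\tilde Y$ which is quasi-pro-\'etale and universally open over $Y$. A pro-\'etale space over an algebraically closed field acquires no new points over a larger field, so $y$ and $\tilde y$ have the same fields of definition. There is thus a smallest one, $K_0(y)$, whose tilt is the completed algebraic closure of the residue field of $\tilde y$. It does not change when $K$ is enlarged.

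This applies to $s$, by Theorem \ref{thm:chart}. Let $K_0'$ be any extension of $K_0$. A finite family in $K_0(s)$ which is independent over $K_0$ remains independent over $K_0'$ in a suitable common extension of $K$ and $K_0'$: amalgamate $K$ with a Gauss extension of $K_0'$. It is therefore enough to prove the proposition after enlarging $K_0$.

\emph{A family through $\E$.} Write $\E=\E_{c'}$, where $c'$ is basic in the centralizer $M'$ of its Newton point, and let $Q'=M'U'$ be the parabolic subgroup to which Theorem \ref{thm:chart} applies. After enlarging $K_0$, some $Q'$-bundle over $K_0$ with Levi bundle $\E_{c'}$ induces a semistable $L$-bundle. Unipotent torsors on affine schemes are trivial, so this bundle is the modification of $\E$ at $\infty$ by some $u\in U'(\BdR)$. Let $\chi$ be a central cocharacter of $M'$ over $\Qp$ with positive weights on $\Lie U'$, and decompose $\log u=\sum_{j>0}u_j$ by weight. Regluing by
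\[
u(z)=\exp\Big(\sum_j z^ju_j\Big),\qquad z\in\Z_p,
\]
defines a family of $L$-bundles over $Z=\underline{\Z_p}\times\Spa K_0^\flat$. Its fibre at $0$ is $\E$. For $z\neq0$ we have $u(z)=\chi(z)u\chi(z)^{-1}$, and $\chi(z)$ is an automorphism of $\E$, so the fibre at $z$ is semistable.

\emph{Deformation of $s$.} Let $Y=\Bun_Q^c\times_{\Bun_L}Z$, which is universally open over $Z$. The reduction $s$ is a $K$-point $y$ of $Y$ above $0$. Choose $\tilde Y$ and $\tilde y$ as before, and let $r\leq d(K_0(y)/K_0)$ be an integer. There are functions $f_1,\dots,f_r$ on $\tilde Y$ whose values $a_i\in K^\flat$ at $\tilde y$ are independent over $K_0^\flat$. For a pseudo-uniformizer $\varpi$ of $K_0^\flat$, the inequalities $|f_i-a_i|\leq|\varpi a_i|$ define an open subset of $\tilde Y_K$. Its image in $|Z_K|=\Z_p$ is open and contains $0$, so it contains some $z\neq0$.

We obtain a point $\tilde y'$ of $\tilde Y$ above $z$, with values in an extension of $K$, at which the $f_i$ are still independent over $K_0^\flat$. Its image $y'$ in $Y$ is a reduction of a semistable bundle over $K_0$. By the semistable case, $r\leq d(K_0(y')/K_0)\leq m$.
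\end{proof}

To treat an arbitrary reduction we join it to a Harder--Narasimhan reduction by elementary steps.

\begin{definition}
Let $\cP$ be a $P_J$-reduction of an $H$-bundle $\E$.
\begin{enumerate}
\item[(1)] If $\delta(\cP)>0$, its \emph{successor} is its refinement.
\item[(2)] If $\delta(\cP)=0$ and $v(\cP)$ is negative on an orbit $O$, the induced $P_{J\cup O}$-bundle is a \emph{successor} of $\cP$.
\end{enumerate}
A \emph{straightening} of $\cP$ is a sequence $\cP=\cP_0,\dots,\cP_k$ in which each term is a successor of the previous one and $\cP_k$ has no successor.
\end{definition}

The weights $\rho$ and $\rho_J$ agree on the coroots of $J$. Hence the integer $\pr{v(\cP)}{2\rho}$ increases by $\delta(\cP)$ in a step of type (1), and by $-\pr{v(\cP)}{2\rho_{J\cup O}}>0$ in a step of type (2). It is at most $\delta(\E)$, being the degree of a subbundle of $\ad\E$. So straightenings exist.

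\begin{theorem}\label{thm:straight}
Let $\E$ be an $H$-bundle over $K_0$, and let $\cP_0,\dots,\cP_k$ be a straightening of a reduction of $\E$ over $K\supset K_0$. Then $v(\cP_k)$ is the Newton point of $\E$, and the reduction $\cP_0$ is defined over some $K_1$ with
\[
d(K_1/K_0)\leq\delta(\E)-\pr{v(\cP_0)}{2\rho}-\sum_{j}\delta(\cP_j).
\]
\end{theorem}

\begin{proof}
The Levi bundle $\E_c$ of $\cP_k$ is semistable with dominant Newton point. The Lie algebra of the unipotent radical therefore has slopes $\geq0$ and no $H^1$, so $\cP_k$ is induced from $\E_c$. Thus $\E\simeq\E_c$ over $K_0$, its Newton point is $v(\cP_k)$, and $\cP_k$ is the image of the obvious reduction under an automorphism $j\exp(u)$. Since $\exp(u)$ preserves that reduction, $\cP_k$ is defined over $K_0$.

We now go backwards, assuming that $\cP_{j+1}$ is defined over $K'$. For a step of type (1), $\cP_j$ is induced from $\cP_{j+1}$ and is defined over $K'$. For a step of type (2), $\cP_j$ amounts to a reduction of the Levi bundle of $\cP_{j+1}$ to $P_J\cap M_{J\cup O}$. Proposition \ref{prop:red} applies to it over $K'$, with
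\[
m=-\pr{v(\cP_j)}{2\rho_{J\cup O}}=\pr{v(\cP_{j+1})-v(\cP_j)}{2\rho}.
\]
The total increase of $\pr{v}{2\rho}$ is $\delta(\E)-\pr{v(\cP_0)}{2\rho}$, and the steps of type (1) account for $\sum_j\delta(\cP_j)$ of it.
\end{proof}

\section{Coverings of open subsets of affine spaces}

Let $V$ be a smooth separated analytic space over $C$. An open subset $U\subset V\times\A^m$ is called \emph{$r$-thick} over $V$ if, for every $K$ and every $v\in V(K)$, the fibre $U_v$ contains all points $x$ of $\A^m_K$ with $d(x)\geq m-r$.

\begin{lemma}\label{lem:thick}
Let $U$ be $0$-thick over $V$.
\begin{enumerate}
\item[(i)] The map $U\to V$ is open and surjective with connected fibres, and pull-back of finite \'etale coverings along it is fully faithful.
\item[(ii)] The open sets $V_a=\{v\in V:(v,a)\in U\}$, for $a\in C^m$, cover $V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The map is smooth, hence open. The maximal points of the closed polydiscs of positive radii in $\A^m_K$ have $d=m$. They form a path-connected set, which is dense because the $K$-points are dense. Hence the fibres are non-empty and connected. For any finite \'etale $V'\to V$, the open and closed subsets of $V'$ and of $U\times_VV'$ therefore correspond to each other. Apply this to graphs of morphisms.

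(ii) The fibre over $v$ is a neighbourhood of the Gauss point of $\A^m_{\mathcal H(v)}$. It thus contains every point at which finitely many given polynomials attain their Gauss norms. Since the residue field of $C$ is infinite, some $a\in\cO_C^m$ is such a point.
\end{proof}

We use the theorem of Gabber and L\"utkebohmert \cite{Lu93} (see also \cite{Han20}), by which every finite \'etale covering of the analytic affine line over a complete algebraically closed field of characteristic zero is trivial.

\begin{proposition}\label{prop:lines}
If $U$ is $1$-thick over $V$, then pull-back is an equivalence between the finite \'etale coverings of $V$ and those of $U$.
\end{proposition}

\begin{proof}
Let $Y\to U$ be finite \'etale. Let $\mathbb D$ be the closed unit disc, and consider the map
\[
h:(U\times_VU)\times\mathbb D\to V\times\A^m,\qquad (v,x,y,\tau)\mapsto(v,x+\tau(y-x)).
\]
Let $W$ be the set of points of $U\times_VU$ whose geometric disc is mapped into $U$, and on whose geometric disc $h^*Y$ is trivial.

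We claim that $W$ is open, and that the two pull-backs of $Y$ to $W$ are isomorphic. The first condition defining $W$ is open because $\mathbb D$ is compact. Where it holds, consider the finite \'etale space of isomorphisms between $h^*Y$ and the constant extension along $\mathbb D$ of $h^*Y|_{\tau=0}$. It has a tautological section along $\tau=0$. For $w\in W$ this section extends uniquely to the geometric disc, and hence to the disc over $\mathcal H(w)$. By \cite[Thm.~3.4.1]{Be93} and compactness, it extends to $W'\times\mathbb D$ for a neighbourhood $W'$ of $w$. After shrinking $W'$ it is still tautological along $\tau=0$. So $W'\subset W$. These local extensions are unique, so they glue, and restriction to $\tau=1$ proves the claim.

Next, $W$ is $0$-thick over $U$ for either projection. Indeed, let $(v,x)\in U(K)$, and let $y$ be a point of $\A^m_K$ with $d(y)=m$. Let $\tau\neq0$ be any point of the affine line over $K(y)$, and let $z$ be the point $x+\tau(y-x)$ of $\A^m_K$. The coordinates of $y$ are rational functions over $K$ of $\tau$ and the coordinates of $z$, so $d(z)\geq m-1$. The whole line through $x$ and $y$ therefore lies in $U_v$, and $Y$ is trivial on it.

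For $a\in C^m$, let $Y_a$ be the restriction of $Y$ to $V_a\times\{a\}$, and let $U_a=\{(v,y):(v,a,y)\in W\}$. Then $U_a$ is $0$-thick over $V_a$, and $Y|_{U_a}$ is the pull-back of $Y_a$. The sets $U_a$ cover $U$, by Lemma \ref{lem:thick}(ii) applied to $W$. A finite intersection of sets $U_a$ is $0$-thick over the corresponding intersection of sets $V_a$. By Lemma \ref{lem:thick}(i), the $Y_a$ therefore glue to a covering of $V$ whose pull-back is $Y$.
\end{proof}

We also recall that removing a nowhere dense closed analytic subset from a connected smooth space leaves it connected \cite[\S3.3]{Be90}. Applied to coverings, this shows that the fundamental group of the complement surjects onto that of the space.

\section{Critical chains}

For an orbit $O\subset J$, let $\omega_O^J$ be the element of the rational span of $J$ which agrees with $\omega_O$ on the coroots of $J$. It is a non-negative combination of roots in $J$, and it depends only on the components of $J$ which meet $O$. We have
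\begin{equation}\label{eq:av}
\pr{\av_Jv}{\omega_O}=\pr{v}{\omega_O-\omega_O^J},\qquad
\omega_O-\omega_O^J=\sum_{\gamma\in\partial J}-\pr{\gamma^\vee}{\omega_O^J}\,\omega_\gamma ,
\end{equation}
and the coefficients in the sum are non-negative. For a $\Gamma$-invariant $v$, write $v\leq0$ if $\pr{v}{\omega_O}\leq0$ for all orbits $O$. It follows that
\begin{equation}\label{eq:neg}
\av_Jv\leq0\qquad\text{if }\pr{v}{\omega_A}\leq0\text{ for all orbits $A$ outside $J$.}
\end{equation}

\begin{lemma}\label{lem:one}
Let $\cP$ be a $P_J$-bundle with $\delta(\cP)=1$. Then $\nu(\cP)$ is positive on exactly one orbit $O\subset J$. The components of $J$ which meet $O$ form a chain $S$. If $n$ is its degree, then $\pr{\nu(\cP)-v(\cP)}{\omega_O}=1/n$.
\end{lemma}

\begin{proof}
Let the refinement of $\cP$ be a $P_{J'}$-bundle, and let $\lambda$ lift it. Decompose the unipotent radical of $\Lie(P_{J'}\cap M_J)$ according to the total multiplicity of each orbit of $J\setminus J'$ in a root. Each summand gives a bundle of positive integral degree, and these degrees add up to $1$. So there is only one summand. Hence $J\setminus J'$ is a single orbit $O$, and, looking at highest roots, each component of $S$ contains exactly one element of $O$.

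Fix a component, of rank $r$, with its element $\alpha\in O$. We have $2\rho_J-2\rho_{J'}=e\,\omega_O^J$, where $e=2-\pr{\alpha^\vee}{2\rho_{J'}}$. For each other node $\gamma$ of the component, the sum of the simple roots on the path from $\alpha$ to $\gamma$, with $\alpha$ omitted, is a positive root of $M_{J'}$ which pairs negatively with $\alpha^\vee$. Hence $e\geq r+1$. Moreover
\[
1=\delta(\cP)=e\pr{\nu(\cP)}{\omega_O^J}=e\pr{\lambda}{\omega_O^J}.
\]
So $e$ divides the order of the fundamental weight of $\alpha$ modulo the root lattice of the component. The index of connection is at most $r+1$, with equality only in type $A$. The component therefore has type $A_{n-1}$ with $n=e$, and $\alpha$ is a node whose number is prime to $n$. No non-trivial automorphism of the diagram fixes such a node, so $S$ is a chain. Finally, $\pr{\nu(\cP)-v(\cP)}{\omega_O}=\pr{\nu(\cP)}{\omega_O^J}=1/n$ by \eqref{eq:av}.
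\end{proof}

\begin{lemma}\label{lem:crit}
Let $S$ be a critical chain of degree $n$.
\begin{enumerate}
\item[(i)] We have $\theta_A<1$ for every orbit $A\subset\partial S$.
\item[(ii)] The image of $\lambda_0$ generates $\pi_1(H_S)_\Gamma\simeq\Z/n$.
\item[(iii)] Let $O\subset S$ be any orbit, and let $y\leq0$ satisfy $y\equiv\epsilon_O\bmod\Z$. Then $y<-\pr{\av_S\theta}{\omega_O}$, and $y<-\theta_A$ for every orbit $A\subset\partial S$.
\end{enumerate}
\end{lemma}

\begin{proof}
Number the orbits of $S$ consecutively as $O_1,\dots,O_{n-1}$, and let $O_k$ satisfy Definition \ref{def:critical}(c). Put $f(i)=\pr{\av_S\theta}{\omega_{O_i}}$ and $f(0)=f(n)=0$, so that $f(k)<1/n$. The inverse Cartan matrix of $A_{n-1}$ is $g(i,j)=\min(i,j)(n-\max(i,j))/n$. By \eqref{eq:av},
\[
f(i)=\sum_{j=1}^{n-1}g(i,j)\,t_j,
\]
where the $t_j$ are non-negative integral combinations of the $\theta_A$ with $A\subset\partial S$, and each $\theta_A$ occurs in some $t_j$. Since $g(k,j)\geq1/n$, we get $\theta_A\leq\sum_jt_j<1$. This proves (i).

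The function $f$ is concave on $\{0,\dots,n\}$ and vanishes at both ends, so it is subadditive as a function on $\Z/n$. For $0<i<n$, the function $j\mapsto g(i,j)+g(n-i,j)$ is concave and equals $1$ at $j=1$ and $j=n-1$. Therefore $f(i)+f(-i)\geq\sum_jt_j\geq\theta_A$.

Put $a=n\pr{\lambda_0}{\omega^S_{O_1}}\in\Z$. We have $\omega^S_{O_i}\equiv i\,\omega^S_{O_1}$ modulo roots. Since $\partial S\cap I=\varnothing$, formulas \eqref{eq:lambda} and \eqref{eq:av} give
\[
\epsilon_{O_i}+f(i)\equiv\pr{\lambda_0}{\omega^S_{O_i}}\equiv ia/n\pmod\Z .
\]
Taking $i=k$ yields $ka\equiv1\bmod n$, which proves (ii).

In (iii), let $O=O_i$. Then $y+f(i)=\ell/n$ for an integer $\ell$ with $i\equiv\ell k\bmod n$. In particular $\ell\neq0$. If $\ell>0$, then $f(i)\leq\ell f(k)<\ell/n$, contrary to $y\leq0$. So $\ell<0$ and $y<-f(i)$. Finally,
\[
-y=f(i)+|\ell|/n>f(i)+|\ell|f(k)\geq f(i)+f(-i)\geq\theta_A. \qedhere
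\]
\end{proof}

\begin{corollary}\label{cor:nest}
Distinct maximal critical chains are disjoint and non-adjacent.
\end{corollary}

\begin{proof}
Suppose that two of them, $S$ and $S'$, meet or are adjacent. Both are connected modulo $\Gamma$ and neither contains the other. Hence there are orbits $A\subset S'\cap\partial S$ and $A'\subset S\cap\partial S'$. They are disjoint from $I$. By \eqref{eq:lambda}, Lemma \ref{lem:crit}(iii) applies to $S$ with $O=A'$ and $y=-\theta_{A'}$, and it gives $\theta_{A'}>\theta_A$. By symmetry $\theta_A>\theta_{A'}$, a contradiction.
\end{proof}

\section{Fundamental groups of period domains}

\subsection{Proof of Theorem \ref{thm:adm}}

By Corollary \ref{cor:nest}, $H_\Sigma$ is the product of the groups $H_S$ over the maximal critical chains, and $\partial\Sigma$ is the union of the sets $\partial S$. In particular $\partial\Sigma\cap I=\varnothing$, so the last paragraph of \S\ref{sec:adm} applies to $\Sigma$. Let $\F^a_\Sigma\subset\F_\Sigma$ be the locus where the modification of $\E_{b_\Sigma}$ is semistable. That modification is then $\E_c$, where $c$ is the basic class given by the image of $\lambda_0$. We put $G_\Sigma=J_c$.

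Each $H_S$ is a Weil restriction of $\mathrm{PGL}_n$. By Lemma \ref{lem:crit}(ii), the corresponding factor of $G_\Sigma$ comes from a division algebra of degree $n$. So $G_\Sigma$ is anisotropic. The next proposition shows that $\F^a_\Sigma$ is non-empty. After twisting by $c$ it is therefore the period domain of a local Shimura datum for $G_\Sigma$.

\begin{proposition}\label{prop:map}
Let $J=\Delta\setminus\partial\Sigma$. Then $\F^a\subset P_Jx_0$ and $q(\F^a)\subset\F^a_\Sigma$.
\end{proposition}

\begin{proof}
Let $x\in P_Jwx_0$ be admissible, where we may assume that $w\mu$ is $M_J$-dominant. For every orbit $A\subset\partial\Sigma$, formula \eqref{eq:ss} for $\cP^x_J$ and Lemma \ref{lem:crit}(i) give
\[
\pr{\mu-w\mu}{\omega_A}\leq\theta_A<1 .
\]
Since $\mu-w\mu$ is a non-negative integral combination of simple coroots, it involves only coroots of $J$. Then $w\mu$ is dominant, so it equals $\mu$, and $x\in P_Jx_0$.

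Suppose that $q(x)\notin\F^a_\Sigma$. Then $\nu(\cP^x_J)$ is positive on an orbit $O$ of some maximal critical chain $S$. Put $y=\pr{\nu(\cP^x_J)}{\omega_O}$. We have $y\equiv\epsilon_O$ by \eqref{eq:int}, and $y\leq0$ by \eqref{eq:ss} for the refinement. Since $\nu(\cP^x_J)$ is $M_J$-dominant, we also have $y\geq\pr{v(\cP^x_J)}{\omega_O}=-\pr{\av_S\theta}{\omega_O}$. This contradicts Lemma \ref{lem:crit}(iii).
\end{proof}

Let $\Omega=P_\Sigma x_0$, a Zariski open subset of $\F$. The fibres of $q:\Omega\to\F_\Sigma$ are the orbits of the unipotent radical of $P_\Sigma$. Hence $q$ is a Zariski locally trivial fibration in affine spaces of dimension $m=\pr{\mu}{2\rho-2\rho_\Sigma}$. Put $J_0=I\cup\Sigma$ and $I_0=I\setminus\Sigma$. The sets $I_0$ and $\Sigma$ are non-adjacent.

\begin{proposition}\label{prop:count}
Let $\bar x\in\F^a_\Sigma(K_0)$, and let $x$ be a point of the fibre $\Omega_{\bar x}\simeq\A^m_{K_0}$. If $\cP_0,\dots,\cP_k$ is a straightening of $\cP^x_{J_0}$ over $K_0(x)$, then
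\[
d(x)\leq m-\sum_j\delta(\cP_j).
\]
\end{proposition}

\begin{proof}
Let $K=K_0(x)$. Choose an $H$-bundle $\E$ over $K_0$ and an isomorphism $\iota:\E_{b,x}\to\E$ over $K$. By Lemma \ref{lem:vect}(ii), there is an automorphism $g$ of $\E$ over some $K'\supset K$ whose fields of definition $K''\supset K$ all satisfy $d(K''/K)\geq\delta(\E)$. We regard $\phi=g\iota$ as an isomorphism $\E_b\to\E$ away from $\infty$. If $\phi$ is defined over $K_3\supset K_0$, then so is $x$. Hence $K\subset K_3$, and $g$ is defined over $K_3$. Thus
\begin{equation}\label{eq:lower}
d(K_3/K_0)\geq d(x)+\delta(\E).
\end{equation}
We construct such a field $K_3\subset K'$ in three stages.

First, use $\phi$ to regard the $\cP_j$ as reductions of $\E$ over $K'$. We have $v(\cP_0)=-\av_{J_0}\theta$. By Theorem \ref{thm:straight}, $\cP_0$ is defined over some $K_1$ with
\[
d(K_1/K_0)\leq\delta(\E)+\pr{\theta}{2\rho-2\rho_{J_0}}-\sum_j\delta(\cP_j).
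\]
The map $\phi$ respects the $P_{J_0}$-reductions, so it has a push-forward $\phi_\Sigma$ to $H_\Sigma$. This is the composite of the modification $\E_{b_\Sigma}\dashrightarrow\E_{b_\Sigma,\bar x}$, which is defined over $K_0$, and an isomorphism between two semistable bundles defined over $K_1$. Hence $\phi_\Sigma$ is defined over $K_1$.

Second, trivialize $\cP_0$ over $\BdR^+(K_1)$. The lattice $\phi(\E_b)$ at $\infty$ is represented by an element of $P_{J_0}(\BdR^+)\mu(t)$. It is thus a $K'$-point $y$ of $H/P(-\mu)$ in the $P_{J_0}$-orbit of the base point. As $P(-\mu)\supset B^-$, this orbit is the product of a flag variety of $H_\Sigma$ and a flag variety of $H_{I_0}$. The first component of $y$ is determined by $\phi_\Sigma$. So $y$ is defined over some $K_2$ with
\[
d(K_2/K_1)\leq\pr{\mu}{2\rho_{I_0}}.
\]

Third, $\phi$ is an isomorphism from $\E_b$ to the modification of $\E$ at $y$, and this modification is defined over $K_2$. By Theorem \ref{thm:class}, $\phi=\phi_0\exp(u)$, where $\phi_0$ is defined over $K_2$ and $u$ is a section of $(\ad\E_b)^{>0}$. Both factors respect the $P_{J_0}$-reductions. We have
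\[
(\ad\E_b)^{>0}=\mathcal U\oplus(\ad\E_{b_\Sigma})^{>0},
\]
where $\mathcal U$ is attached to the unipotent radical of $P_{J_0}$. The second component of $u$ is $\log(\phi_{0,\Sigma}^{-1}\phi_\Sigma)$, which is defined over $K_2$. By Lemma \ref{lem:vect}(i), $\phi$ is defined over some $K_3$ with
\[
d(K_3/K_2)\leq\deg\mathcal U=\pr{\nu}{2\rho-2\rho_{J_0}}.
\]
The three bounds add up to $\delta(\E)+m-\sum_j\delta(\cP_j)$, and we conclude by \eqref{eq:lower}.
\end{proof}

\begin{proposition}\label{prop:codim}
Let $\bar x\in\F^a_\Sigma(K_0)$. Every point $x$ of $\Omega_{\bar x}$ with $d(x)\geq m-1$ is admissible.
\end{proposition}

\begin{proof}
Suppose not, and take a straightening as in Proposition \ref{prop:count}. Then $\sum_j\delta(\cP_j)\leq1$. By \eqref{eq:neg}, $v(\cP_0)\leq0$, and steps of type (2) preserve the condition $v\leq0$. But $v(\cP_k)$ is dominant and non-zero, so it is not $\leq0$. Hence there is exactly one step of type (1). It starts from $\cP=\cP^x_J$ for some $J\supset J_0$, where $\delta(\cP)=1$ and $\nu(\cP)\not\leq0$. Let $O$, $S$ and $n$ be given by Lemma \ref{lem:one}. We show that $S$ is critical.

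Condition (a) holds because $\partial S$ is disjoint from $J\supset I$. The vector $\nu(\cP)$ is fixed by $\av_{J\setminus O}$, and $\pr{\nu(\cP)}{\omega_A}=-\theta_A\leq0$ for the orbits $A$ outside $J$. By \eqref{eq:neg}, the number
\[
y=\pr{\nu(\cP)}{\omega_O}=1/n-\pr{\av_S\theta}{\omega_O}
\]
must be positive. It is at most $1/n$, so $y=\epsilon_O$ by \eqref{eq:int}. This is condition (c).

If (b) failed, the push-forward of $\cP$ to $H_S$ would be $\E_{b_S}$. Then $\nu(\cP)$ and $-\theta$ would agree on the roots in $S$. They also agree on $\omega_A$ for $A\subset\partial S$, so \eqref{eq:av} would give $y=-\theta_O\leq0$. Hence (b) holds.

It follows that $S\subset\Sigma\subset J$, so $S$ is a union of components of $\Sigma$. The push-forward of $\cP$ to $H_S$ is then a factor of the semistable bundle $\E_{b_\Sigma,\bar x}$. This is impossible, because $\nu(\cP)$ is positive on $O$.
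\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adm}]
By Propositions \ref{prop:map} and \ref{prop:codim}, the set $U=\Omega\cap\F^a$ is $1$-thick over $\F^a_\Sigma$, locally on the base. In particular $q$ is surjective, which proves (i). The period domains are connected \cite{GL22}. Coverings and their morphisms glue, so Proposition \ref{prop:lines} shows that the composite
\[
\pi_1(U)\to\pi_1(\F^a)\to\pi_1(\F^a_\Sigma)
\]
is an isomorphism. The first map is surjective, since $U$ is Zariski open and dense in $\F^a$. This proves (ii).

If $\Sigma=\varnothing$, then $\F^a_\Sigma$ is a point. Suppose that $\Sigma\neq\varnothing$, so that $\dim\F_\Sigma>0$ by Definition \ref{def:critical}(b). The domain $\F^a_\Sigma$ is defined over a finite extension $E$ of $\Qb$. Over $E$ it carries a pro-\'etale torsor under the compact group $G_\Sigma(\Qp)$, whose fibres at classical points are the crystalline representations attached to the corresponding filtered isocrystals \cite[Lectures 22--24]{SW20}. We show that the resulting homomorphism $\pi_1(\F^a_\Sigma)\to G_\Sigma(\Qp)$ has infinite image.

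Suppose the image is finite. After enlarging $E$, there is a geometrically connected finite \'etale covering $Y$ over $E$, with $Y(E)\neq\varnothing$, on which the torsor is geometrically trivial. On $Y$ the torsor is then pulled back from $E$, so the representations at the points of $Y(E)$ are all conjugate. Their filtered isocrystals with $G_\Sigma$-structure are therefore isomorphic. Thus the image of $Y(E)$, a non-empty open subset of $\F_\Sigma(E)$, lies in one orbit of the $\sigma$-compact group $J_{b_\Sigma}(\Qp)$. Since $E$ has infinite residue field and $\dim\F_\Sigma>0$, compact subsets of $\F_\Sigma(E)$ are nowhere dense. This contradicts Baire's theorem and proves (iii).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:qs}]
All $\epsilon_O$ equal $1$ and $\pr{\av_S\theta}{\omega_O}\geq0$, so no chain is critical. Hence $\Omega$ is an affine space, and both $\Omega\cap\F^a$ and the larger set $\Omega\cap\F^{wa}$ are $1$-thick over a point. They are simply connected by Proposition \ref{prop:lines}, and therefore so are $\F^a$ and $\F^{wa}$.
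\end{proof}

\begin{example}\label{ex:six}
Let $H=\mathrm{PGL}_6$, and let $b_0$ come from the isoclinic isocrystal of slope $2/3$. Then $G=\mathrm{PGL}_2(D)$ for a division algebra $D$ of degree $3$, so $G$ is simple and isotropic. Take $\mu=(1,0,0,0,0,0)$, and let $b$, viewed in $H$, have slopes $(1,1,\frac34,\frac34,\frac34,\frac34)$. Then $\Delta\setminus I=\{\alpha_2\}$, and
\[
(\epsilon_i)=\big(\tfrac13,\tfrac23,1,\tfrac13,\tfrac23\big),\qquad
(\theta_i)=\big(\tfrac23,\tfrac13,\tfrac14,\tfrac16,\tfrac1{12}\big).
\]
All $\theta_i$ are positive, so the datum is Hodge--Newton irreducible. The only critical chain is $\{\alpha_1\}$, for which $\frac12\theta_2+\epsilon_1=\frac12$. The class $b_\Sigma\in B(\mathrm{PGL}_2)$ is trivial. Hence $\F^a\subset\mathbb P^5$ has the same fundamental group as Drinfeld's upper half-plane.
\end{example}

\subsection{Proof of Theorem \ref{thm:wa}}\label{sec:wa}

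Now $\mu$ is arbitrary and $b\in G(\Qb)$. We identify $G_C$ with $H_C$ and put $N=\dim\F$. Each $\lambda\in\Lambda$ can be written as $g\lambda^-g^{-1}$, with $g\in H(C)$ and $\lambda^-\in X_*(T)_{\mathbb Q}$ antidominant. The element $\lambda^-$ is $\Gamma$-invariant. Put $s(\lambda)=(\nu_b,\lambda)-(\mu,\lambda^-)$. We use Totaro's Hilbert--Mumford criterion in the following form.

\begin{theorem}[{\cite{To96}, \cite[Thm.~9.7.3]{DOR10}}]
A point $x\in\F(K)$ is weakly admissible if and only if, for every $\lambda=g\lambda^-g^{-1}\in\Lambda$, one has
\begin{equation}\label{eq:HM}
(w\mu-\mu,\lambda^-)\leq s(\lambda),\qquad\text{where }x\in gB^-(K)wx_0 .
\end{equation}
\end{theorem}

The left side of \eqref{eq:HM} is non-negative and vanishes on the open cell. Since $\F^{wa}\neq\varnothing$, we have $s(\lambda)\geq0$ for all $\lambda\in\Lambda$. Hence every point $x$ with $d(x)=N$ is weakly admissible, and $\F^{wa}$ is connected by Lemma \ref{lem:thick}.

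Write $\lambda^-=-\sum_Om_O\omega_O$. If $m_O>0$, the cocharacter $g(-\omega_O)g^{-1}$ does not depend on $g$. Being canonically attached to $\lambda$, it belongs to $\Lambda$. Both sides of \eqref{eq:HM} are additive for this decomposition, so it is enough to test those $\lambda$ with $\lambda^-=-\omega_O$ for some $O$.

The cells of codimension one are the $gB^-s_\alpha x_0$ with $\pr{\mu}{\alpha}>0$. Such a cell violates \eqref{eq:HM} exactly when $\alpha\in O$ and $\lambda\in\Lambda(\alpha)$. In that case its closure $D_\alpha(\lambda)$ is disjoint from $\F^{wa}$.

\begin{lemma}\label{lem:borel}
Let $\lambda\in\Lambda(\alpha)$ and $\lambda'\in\Lambda(\alpha')$, where $\alpha$ and $\alpha'$ have different orbits $O$ and $O'$. Then $P(\lambda)\cap P(\lambda')$ contains a Borel subgroup.
\end{lemma}

\begin{proof}
Two parabolic subgroups of $J_b$ over $\Qp$ contain a common maximal split torus. We may therefore conjugate each of $\lambda$ and $\lambda'$ inside its own parabolic subgroup of $J_b$ so that they commute. This changes neither $P(\lambda)$, $P(\lambda')$ nor $s(\lambda)$, $s(\lambda')$, and now $\lambda+\lambda'\in\Lambda$.

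Conjugate both into $T$ so that their sum is antidominant. They become $-\omega_O+\beta$ and $-\omega_{O'}+\beta'$, where $\beta$ and $\beta'$ are non-negative integral combinations of simple roots. The sum $\beta+\beta'$ is $\Gamma$-invariant, and
\[
0\leq s(\lambda+\lambda')=s(\lambda)+s(\lambda')-\pr{\mu}{\beta+\beta'}<\pr{\mu}{\alpha+\alpha'-\beta-\beta'} .
\]
So $\beta+\beta'$ cannot involve both $\alpha$ and $\alpha'$. By symmetry and $\Gamma$-invariance we may assume that it involves no root of $O$. As $-\omega_O+\beta$ has the same length as $\omega_O$, we get $(\beta,\beta)=2(\omega_O,\beta)=0$, so $\beta=0$.

For $\gamma\in O$ we have $\pr{\gamma^\vee}{-\omega_{O'}+\beta'}=\pr{\gamma^\vee}{\beta'}\leq0$. For $\gamma\notin O$ the same inequality holds because the sum is antidominant. Thus both cocharacters are antidominant, and both parabolic subgroups contain $B^-$.
\end{proof}

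\begin{proof}[Proof of Theorem \ref{thm:wa}]
Assume (iii). The sets $\Lambda(\alpha)$ with $\alpha$ in a given orbit are nested, so each orbit contributes at most one parabolic subgroup $P(\lambda)$. The spherical building of $H_C$ is a flag complex \cite[\S3]{Ti74}. By Lemma \ref{lem:borel}, all these subgroups therefore contain one Borel subgroup $B'$. The divisors $D_\alpha(\lambda)$ with $\lambda\in\Lambda(\alpha)$ are stable under $B'$, so they miss its open orbit $\Omega\simeq\A^N$.

Over any $K$, a point of $\Omega$ which is not weakly admissible thus lies in a cell of codimension at least two. Hence $\Omega\cap\F^{wa}$ is $1$-thick over a point, and (i) follows from Proposition \ref{prop:lines}.

For (ii), let $f$ be an invertible function, let $a$ be a $C$-point of $\Omega\cap\F^{wa}$, and let $y$ be the Gauss point of $\Omega$. As in the proof of Proposition \ref{prop:lines}, the affine line through $a$ and $y$ lies in $\F^{wa}$. An entire function without zeros is constant, so $f-f(a)$ vanishes at $y$. Since $d(y)=N$ and $\F^{wa}$ is smooth and connected, $f$ is constant.

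Conversely, suppose that $\lambda,\lambda'\in\Lambda(\alpha)$ have $P(\lambda)\neq P(\lambda')$. The stabilizer of $D_\alpha(\lambda)$ is the maximal parabolic subgroup of type $\alpha$ containing $P(\lambda)$. The Weil group of $\Qp$, with its action twisted by $b$, fixes $P(\lambda)$ and $P(\lambda')$ and permutes transitively the maximal parabolic subgroups containing each. So if these two groups shared the one of type $\alpha$, they would be equal. Hence $D_\alpha(\lambda)\neq D_\alpha(\lambda')$.

These two prime divisors are translates under $H(C)$, so their difference is the divisor of a rational function $f$. It is non-constant and invertible on $\F^{wa}$, and (ii) fails. After scaling, $f$ is one of the coordinates of a closed unit polydisc embedded in $\F$ around a general point of $D_\alpha(\lambda)$. The Gauss point $y$ of this polydisc has $d(y)=N$ and so lies in $\F^{wa}$. The residue class of $f$ is a variable in the residue field of $\mathcal H(y)$, so $f$ is not a square in $\mathcal H(y)$. Adjoining $\sqrt f$ therefore gives a non-trivial \'etale double covering of $\F^{wa}$, and (i) fails.
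\end{proof}

\begin{example}
Let $D$ be an isocrystal of rank $n$, and consider filtrations with jumps $h_1\leq\dots\leq h_n$ for which $\F^{wa}\neq\varnothing$. By Theorem \ref{thm:wa}, $\F^{wa}$ is simply connected if and only if, for each $0<r<n$, there is at most one sub-isocrystal $D'$ of rank $r$ whose Newton number satisfies
\[
t_N(D')<h_1+\dots+h_{r-1}+h_{r+1}.
\]
Take $n=2$ and jumps $(0,k)$ with $k>0$. If $D$ is simple there is no such line, and $\F^{wa}=\mathbb P^1$. For slopes $(0,k)$ there is one, and $\F^{wa}=\A^1$. For distinct positive slopes there are two, and $\F^{wa}=\mathbb G_m$. For equal integral slopes there are infinitely many, and $\F^{wa}$ is Drinfeld's upper half-plane.
\end{example}

\end{document}
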